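# Infinitely many solutions of the prescribed scalar curvature problem without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wei and Yan conjectured that the prescribed scalar curvature equation has infinitely many positive solutions when the maximum set of $K$ is a closed manifold of positive dimension. Ji and Pu showed that this can fail when $K$ is flat of order $N-2$ along that manifold. We prove the conjecture for $N\ge5$ and every flatness order $m\in[2,N-2)$, under a nondegeneracy condition in the normal directions. The manifold has arbitrary dimension, geometry and topology, and $K$ need not be symmetric or nearly symmetric. In particular, a smooth function on $\mathbb S^N$, $N\ge5$, with a positive-dimensional Morse–Bott manifold of positive local maxima is the scalar curvature of a sequence of conformal metrics whose volumes tend to infinity.

## 1. Introduction

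Put $s=N-2$ and $p=\frac{N+2}{N-2}$. After stereographic projection, the problem of prescribing scalar curvature in the conformal class of the round sphere becomes
$$-\Delta u=Ku^p,\qquad u>0,\qquad u\in D^{1,2}(\mathbb R^N).\tag{1}$$
For $K\equiv1$ it is solved by the bubbles
$$U_z(y)=(Ns)^{s/4}\Big(\frac{\varepsilon}{\varepsilon^2+|y-x|^2}\Big)^{s/2},\qquad z=(x,\varepsilon)\in\mathbb H:=\mathbb R^N\times(0,\infty).$$

### Previous results

Wei and Yan [WY] proved that (1) has infinitely many solutions if $N\ge5$, $K$ is radial, and
$$K(y)=K_0-c_0\big||y|-r_0\big|^m+O\big(\big||y|-r_0\big|^{m+\theta}\big)\tag{2}$$
with $K_0,c_0,r_0,\theta>0$ and $2\le m<N-2$. Their solutions consist of many bubbles on a regular polygon. They proposed the following.

**Conjecture** [WY]. *If the maximum set of $K$ is an $l$-dimensional smooth manifold without boundary, $1\le l\le N-1$, then (1) has infinitely many solutions.*

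The later positive results require exact or asymptotic symmetry.

- Peng, Wang and Wei [PWW] treated functions invariant under the rotations of a plane, allowing also circles of saddle points. Further symmetric solutions were found in [GMPY, DMW].
- Li, Wei and Yang removed exact symmetry when the maximum set is a round sphere; we quote their theorem from [JP, §1]. They assume (2) with constant $c_0$, with $\theta>2$ and $\min\{\frac{N-2}2,2\}<m<N-2$, together with an inequality for a trigonometric series depending on $N$.
- For general hypersurfaces, Leung [Le] expanded the reduced energy for bubbles of comparable sizes, as a step towards the conjecture.

In the other direction, Ji and Pu [JP] constructed, for each $N\ge4$, a function satisfying (2) with $m=N-2$ for which (1) has finitely many solutions. So the conjecture needs a flatness restriction. What remained open is the range $m<N-2$ of Wei and Yan.

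### Results

Let $M\subset\mathbb R^N$ be a smooth compact connected submanifold without boundary, with $1\le\dim M\le N-1$. Write $d=\operatorname{dist}(\cdot,M)$, and let $\pi$ be the nearest point projection. Points near $M$ are written $\xi+n$, with $\xi\in M$ and $n\perp T_\xi M$. Let $K\in L^\infty(\mathbb R^N)$ be $C^1$ near $M$, and consider these conditions near $M$.

**(K1)** $K(\xi+n)=K_0-h(\xi,n)+o(|n|^m)$ uniformly in $\xi$. Here $K_0>0$, $h$ is continuous, and $h(\xi,\cdot)$ is even, convex, homogeneous of degree $m$, and positive for $n\neq0$.

**(K2)** $C^{-1}d^{m-1}\le|\nabla K|\le Cd^{m-1}$.

**(K3)** $n\cdot\nabla K(\xi+n)\le-C^{-1}|n|^m$, and the component of $\nabla K(\xi+n)$ in $T_\xi M$ is $O(|n|^m)$.

If $K$ is smooth, (K2) and (K3) follow from (K1) by Taylor's formula. Condition (K1) holds for the profiles $h=c(\xi)|n|^m$ with $c>0$. It holds with $m=2$ whenever $M$ is a *Morse–Bott manifold of local maxima* on which $K>0$, that is, a critical manifold with negative definite normal Hessian.

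**Theorem A.** *Let $N\ge5$ and $\frac{2(N-2)}{N-1}<m<N-2$; this includes every $m\in[2,N-2)$. Assume (K1) and (K2).*

*(a) Problem (1) has infinitely many solutions. More precisely, there are solutions*
$$u_k=\big(K_0^{-s/4}+o(1)\big)\sum_{i=1}^{n_k}U_{(x_{k,i},\,\varepsilon_{k,i})},\qquad 1\le n_k\le k,$$
*where $o(1)\to0$ uniformly on $\mathbb R^N$ and $\max_i\,(\varepsilon_{k,i}+d(x_{k,i}))\to0$ as $k\to\infty$. In particular $\sup u_k\to\infty$.*

*(b) If (K3) also holds, every subsequence of $(u_k)$ has infinitely many blow-up points on $M$. Moreover $n_k\to\infty$ and $\int|\nabla u_k|^2\to\infty$.*

**Corollary B.** *Let $N\ge5$. Suppose that $K\in C^\infty(\mathbb S^N)$ has a closed Morse–Bott manifold of local maxima, of dimension between $1$ and $N-1$, on which $K>0$. Then $K$ is the scalar curvature of a sequence of smooth metrics, conformal to the round one, whose volumes tend to infinity.*

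The bound $m<N-2$ is sharp, because the example of [JP] satisfies (K1)–(K3) with $m=N-2$. Away from $M$ we assume only that $K$ is bounded: there is no sign, pinching or index-counting condition. For nonsmooth $K$, condition (K2) is an additional hypothesis compared with (2).

### Method

As in [WY], the number $k$ of bubbles is the large parameter. We do not choose an approximate configuration in advance. We let a topological argument find the positions and scales, and we allow some bubbles to disappear. There are three main steps.

1. We carry out a finite-dimensional reduction, in the tradition of [Ba, Re], on *all* configurations of sufficiently small total interaction, including towers and clusters. The error in the equation of each bubble is small relative to that bubble's own terms, uniformly in $k$ (§3).
2. We prove an a priori bound that confines a descent flow to this region (§4). It uses dilations with nearly logarithmic weights. Weighted dilations go back to Bahri [Ba], and the confinement is related to Struwe's monotonicity trick [St].
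3. We construct a linking from chains of $k$ bubbles placed on a topologically nontrivial family of loops in $M$ (§5). The loops are those of the Lyusternik–Fet theorem on closed geodesics [LF].

## 2. Preliminaries

Multiplying $u$ by a constant, we assume $K_0=1$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $N,M,K$, and never on $k$. Let $G(y)=c_N|y|^{-s}$ be the fundamental solution of $-\Delta$, let $U=U_{(0,1)}$, and put
$$I(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int Ku_+^{p+1},\qquad S=\frac1N\int U^{p+1}.$$

### The sphere of one bubble

On $\mathbb H$ we use the derivatives $\partial_0=\varepsilon\,\partial/\partial\varepsilon$ and $\partial_\alpha=\varepsilon\,\partial/\partial x^\alpha$, $1\le\alpha\le N$. Set
$$d\nu_z=U_z^{p+1}dy,\qquad Y_{z,\alpha}=\frac{\partial_\alpha U_z}{U_z},\qquad \mathcal L_zf=-U_z^{-p}\Delta(U_zf).$$
Identify $\mathbb R^N\cup\{\infty\}$ with $\mathbb S^N$ by stereographic projection in the variable $(y-x)/\varepsilon$. Then $\nu_z$ is a fixed multiple of the round measure, the $Y_{z,\alpha}$ are $s/2$ times the coordinate functions, and $\mathcal L_z=1-\frac4{Ns}\Delta_{\mathbb S^N}$. Thus the $Y_{z,\alpha}$ span $\ker(\mathcal L_z-p)$, have mean zero, and are orthogonal with a common squared norm $\gamma_0$.

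Let $\Pi_z$ be the orthogonal projection onto this kernel, and put
$$T_zg=\mathcal L_z^{-1}g=U_z^{-1}\,G*(U_z^pg),$$
$$R_z=(\mathcal L_z-p)^{-1}(1-\Pi_z)=(1-pT_z+\Pi_z)^{-1}T_z(1-\Pi_z).$$
The kernel of $T_z$ is a multiple of the chordal distance to the power $-s$. For $\varrho>N/2$ we therefore have the standard bounds
$$T_z:L^1\to L^{N/s,\infty},\qquad R_z:L^1\to L^1,\qquad T_z,R_z:L^\varrho\to C(\mathbb S^N).\tag{3}$$
The norms are taken with respect to $\nu_z$, and the bounds do not depend on $z$.

### The energy of one bubble

Put
$$r=\varepsilon+d(x),\qquad \Gamma(z)=\frac1{p+1}\int(1-K)\,d\nu_z,\qquad\text{so that}\quad\partial_\alpha\Gamma=\int(1-K)Y_{z,\alpha}\,d\nu_z .$$

**Lemma 1.** *For small $r$ the following hold.*

1. *$\int|1-K|\,d\nu_z\lesssim r^m$ and $\Gamma\asymp r^m$. Moreover $\partial_0\Gamma\le(m+o(1))\Gamma$ as $r\to0$.*
2. *$|\partial_\alpha\Gamma|\lesssim\int|K-K(x)|\,d\nu_z\lesssim\varepsilon r^{m-1}$.*
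3. *If $\varepsilon\to0$ and $x\to\bar x$, then $\partial_0\Gamma=o(\varepsilon)$ and $(\partial_\alpha\Gamma)_{\alpha\ge1}=-c_1\varepsilon\nabla K(\bar x)+o(\varepsilon)$, with $c_1=c_1(N)>0$.*

*Proof.* We have $|1-K|\lesssim d^m$ everywhere. For $x$ near $M$ and all $y$,
$$|K(y)-K(x)|\lesssim|y-x|\,(d(x)+|y-x|)^{m-1}.$$
Since $U^{p+1}\lesssim(1+|y|)^{-2N}$ and $m<N$, these bounds give the first estimate and part 2. Part 3 follows by dominated convergence.

For the rest, take any sequence with $r\to0$ and write $x=\xi+n$. Along a subsequence, $(\xi,n/r,\varepsilon/r)\to(\hat\xi,\hat n,\hat\varepsilon)$ with $|\hat n|+\hat\varepsilon=1$. Let $y^\perp$ be the component of $y$ normal to $M$ at $\hat\xi$, and put
$$g(n,\varepsilon)=\frac1{p+1}\int h(\hat\xi,n+\varepsilon y^\perp)\,U^{p+1}(y)\,dy .$$
By (K1) and dominated convergence,
$$r^{-m}\Gamma\to g(\hat n,\hat\varepsilon)>0,\qquad r^{-m}\partial_0\Gamma\to\frac{d}{d\lambda}\Big|_{\lambda=1}g(\hat n,\lambda\hat\varepsilon).$$
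The function $g$ is even and convex in $n$. For $\lambda\ge1$ this gives
$$g(\hat n,\lambda\hat\varepsilon)\le g(\lambda\hat n,\lambda\hat\varepsilon)=\lambda^mg(\hat n,\hat\varepsilon).$$
So the second limit is at most $m$ times the first. ∎

### Configurations

For $\mathbf z=(z_1,\dots,z_k)\in\mathbb H^k$, a subscript $i$ refers to $z_i$, and $\partial_{i\alpha}$ is $\partial_\alpha$ acting on $z_i$. Define
$$q_{ij}=\int U_i^pU_j=\int\nabla U_i\cdot\nabla U_j,\qquad b_i=\sum_{j\ne i}q_{ij},\qquad a_i=\varepsilon_ir_i^{m-1},$$
$$W=\sum_iU_i,\qquad A=\sum_i\Gamma(z_i),\qquad B=\sum_{i<j}q_{ij},$$
$$D_{ij}^2=\varepsilon_i^2+\varepsilon_j^2+|x_i-x_j|^2,\qquad t_{ij}=\frac{D_{ij}^2}{\varepsilon_i\varepsilon_j}.$$
Since the $Y_{i\alpha}$ are bounded, $|\partial_{i\alpha}q_{ij}|\lesssim q_{ij}$. Moreover
$$q_{ij}=Q(t_{ij}),\qquad Q(t)\asymp t^{-s/2},\qquad -\frac{tQ'(t)}{Q(t)}\to\frac s2\quad(t\to\infty).\tag{4}$$
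Indeed, $q_{ij}$ is Möbius invariant, and so is $t_{ij}$, which is $2\cosh$ of the hyperbolic distance in $\mathbb H$. We may therefore take concentric bubbles with scales $1$ and $\lambda\le1$. Then $t=\lambda+\lambda^{-1}$ and $Q=\lambda^{s/2}\int U^p(y)U(\lambda y)\,dy$. As $\lambda\to0$, this integral has a positive limit and its derivative in $\log\lambda$ tends to zero.

### Parameters

Set
$$\beta=\frac{ms}{s-m}-1,\qquad \chi=\min\Big\{s+1-\frac sm,\ s-1\Big\}.$$
Our assumptions $s\ge3$ and $\frac{2s}{s+1}<m<s$ give
$$\beta>1,\qquad\chi>s/m.\tag{5}$$
Let $\gamma=(\beta-1)/2$, $L=\log k$, $\eta=k^{-\beta}L$ and $\Lambda=L^{1/3}$. We work, for large $k$, in the open set
$$\mathcal O=\Big\{\mathbf z\in\mathbb H^k:\ \sum_ir_i^m+B<k^{-1-\gamma}\Big\}.$$
Note that $\eta=o(k^{-1-\gamma})$. For any family of at most $k$ bubbles with small $r_i$ and $A\le\eta$,
$$\Big(\sum_i\varepsilon_i^{s/2}\Big)^2\le k^{(2-s/m)_+}\Big(\sum_i\varepsilon_i^m\Big)^{s/m}\le k^{-\chi+o(1)}A.\tag{6}$$
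Here we used $\beta(s/m-1)=s+1-s/m$.

## 3. A reduction with localized errors

Fix $\varrho=N/2+\gamma N/8$. Norms of functions carrying the index $i$ are taken with respect to $\nu_i$.

**Proposition 2.** *There is $\sigma>0$ such that the following holds for large $k$, with $\delta=k^{-\sigma}$. There are smooth maps $\psi_i:\mathcal O\to C(\mathbb S^N)$ and $c_i=(c_{i\alpha}):\mathcal O\to\mathbb R^{N+1}$ such that*
$$u=\sum_i(1+\psi_i)U_i,\qquad F(\mathbf z)=I(u)-kS$$
*satisfy $F\in C^1(\mathcal O)$ and:*

*(a) $\|\psi_i\|_\infty\le\delta$, $|c_i|\lesssim a_i+b_i$, and $-\Delta u=Ku^p+\sum_{i,\alpha}c_{i\alpha}U_i^pY_{i\alpha}$.*

*(b) $g_i=\mathcal L_i\psi_i$ satisfies $\|g_i\|_\varrho\lesssim1$ and $\|g_i\|_1\lesssim r_i^m+b_i$.*

*(c) $|\partial_{i\alpha}F-\gamma_0c_{i\alpha}|\lesssim\delta|c_i|+\sum_{j\ne i}q_{ij}|c_j|$.*

*(d) $|\partial_{i\alpha}(F-A+B)|\lesssim\delta(a_i+b_i)$.*

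*(e) $|F-A+B|\lesssim\delta(A+B)$.*

*Proof.* **Step 1: the other bubbles, seen from the $i$-th sphere.** Put $v_i=(W-U_i)/U_i$. Then $\int v_i\,d\nu_i=b_i$. Also $v_i=T_i\big(\sum_{j\ne i}U_j^p/U_i^p\big)$, and the argument of $T_i$ has $L^1$ norm $b_i$. By (3),
$$\nu_i\{v_i>\lambda\}\lesssim(b_i/\lambda)^{N/s}\qquad(\lambda>0).$$
Hence $\|v_i\|_{N/(N-1)}\lesssim b_i$, and for fixed exponents $t>0$,
$$\int_{v_i>1}v_i^t\,d\nu_i\lesssim b_i^{N/s}\quad(t<\tfrac Ns),\qquad\int_{v_i\le\lambda}v_i^t\,d\nu_i\lesssim b_i^{N/s}\lambda^{t-N/s}\quad(t>\tfrac Ns).\tag{7}$$
Define
$$\Omega_i=v_i\mathbf 1_{\{v_i\le1\}}+v_i^{p-1}\mathbf 1_{\{1<v_i\le4k\}}.$$
Since $N\ge5$, we have $p-1<N/s<\min\{p,2\}$. From (7) and $b_i\le k^{-1-\gamma}$ we obtain
$$\|\Omega_i\|_1\lesssim b_i,\qquad\|v_i\Omega_i\|_1\lesssim b_i(kb_i)^{2/s},\qquad\|\Omega_i\|_\varrho^\varrho\lesssim b_i^{N/s}k^{(4\varrho-N)/s}\le k^{-\gamma N/(2s)}.$$
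Also $K$ is bounded and $\|K-1\|_{L^1(\nu_i)}\lesssim k^{-1}$. We can therefore fix $\sigma>0$ so small that, for large $k$,
$$\|\Omega_i\|_\varrho+\|K-1\|_{L^\varrho(\nu_i)}+\|K-1\|_{L^N(\nu_i)}+r_i^m+b_i+(kb_i)^{2/s}\le\delta^2.\tag{8}$$
In particular, by Hölder's inequality,
$$\int(|K-1|+\Omega_i)\,v_i\,d\nu_i\lesssim\delta b_i.\tag{9}$$

**Step 2: one equation on each sphere.** Fix a smooth function $\phi:[0,\infty)\to[0,1]$ that vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. Define a partition of unity by
$$\theta_i=\frac{U_i\,\phi(kU_i/W)}{\sum_jU_j\,\phi(kU_j/W)}.$$
The denominator lies between $W/2$ and $W$. So $\theta_i\le2/(1+v_i)$ everywhere, $\theta_i=0$ where $v_i\ge4k$, and $1/(1+v_i)\le\theta_i\le1$ where $v_i\le1$.

For $\psi\in C(\mathbb S^N)^k$ with $\|\psi\|:=\max_i\|\psi_i\|_\infty\le\delta$, put
$$f_i=1+\psi_i,\qquad u_i=f_iU_i,\qquad u=\sum_iu_i,\qquad e_i=\theta_iK\,\frac{u^p-\sum_ju_j^p}{U_i^p}.$$
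We claim that
$$|e_i|\lesssim\Omega_i,\qquad|e_i(\psi)-e_i(\psi')|\lesssim\Omega_i\|\psi-\psi'\|.\tag{10}$$
The derivative of $u^p-\sum u_j^p$ in a direction $\dot\psi$ of norm one is $p\sum_j(u^{p-1}-u_j^{p-1})U_j\dot\psi_j$. Where $v_i\le1$, both the function and this derivative are $O(U_i^pv_i)$. Elsewhere both are $O(W^p)$, and the bounds on $\theta_i$ give (10).

Where $v_i\le1$, Taylor's formula gives more precisely
$$e_i=pv_i+O\big((\delta+|K-1|)v_i+v_i^{\min\{p,2\}}\big).$$
Together with (7)–(10), this yields
$$\|e_i-pv_i\|_1\lesssim\delta b_i.\tag{11}$$

We now solve the system
$$\mathcal L_if_i=Kf_i^p+e_i+\sum_\alpha c_{i\alpha}Y_{i\alpha},\qquad\int U_i^pY_{i\alpha}(u-W)\,dy=0.\tag{12}$$
Put $\mathcal N_i=Kf_i^p-1-p\psi_i+e_i$. Then (12) is equivalent to
$$\psi_i=R_i\mathcal N_i-\Pi_i\Big(\sum_{j\ne i}\psi_jU_j/U_i\Big),\qquad\sum_\alpha c_{i\alpha}Y_{i\alpha}=-\Pi_i\mathcal N_i.\tag{13}$$
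We have $|\mathcal N_i|\lesssim|K-1|+\delta^2+\Omega_i$. The pointwise Lipschitz constant of $\mathcal N_i$ in $\psi$ is $O(|K-1|+\delta+\Omega_i)$. The projection term in the formula for $\psi_i$ is linear in $\psi$ and has norm $O(b_i\|\psi\|)$.

By (3) and (8), that formula defines a map from the ball $\|\psi\|\le\delta$ into a ball of radius $O(\delta^2)$, with Lipschitz constant $O(\delta)$. So it has a unique fixed point.

The quotients $U_z/U$ are positive elements of $C(\mathbb S^N)$ that depend smoothly on $z$. By the formulas for $T_z$ and $R_z$, the fixed point map is smooth in $(\mathbf z,\psi)$. The implicit function theorem shows that $\psi$, $c$ and $u\in D^{1,2}$ depend smoothly on $\mathbf z$. Multiplying (12) by $U_i^p$ and summing gives the equation in (a).

**Step 3: localized estimates.** Let $\bar f_i=K(x_i)^{-1/(p-1)}=1+O(r_i^m)$ and $\zeta_i=f_i-\bar f_i$. The constant $\bar f_i$ solves $\mathcal L_i\bar f_i=K(x_i)\bar f_i^p$. Subtracting this from (12) gives
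$$(\mathcal L_i-p)\zeta_i=(K-K(x_i))(1+O(\delta))+O(\delta|\zeta_i|)+e_i+\sum_\alpha c_{i\alpha}Y_{i\alpha}.\tag{14}$$
By (13), $\Pi_i\zeta_i=O(\delta b_i)$. Apply $R_i$ to (14), use Lemma 1, and absorb the term $\delta\|\zeta_i\|_1$. This gives
$$\|\zeta_i\|_1\lesssim a_i+b_i,\qquad\|\psi_i\|_1\lesssim r_i^m+b_i.\tag{15}$$
Now test (14) with $Y_{i\alpha}$ and use (11):
$$\gamma_0c_{i\alpha}=-\int(K+pv_i)Y_{i\alpha}\,d\nu_i+O(\delta(a_i+b_i))=\partial_{i\alpha}(A-B)+O(\delta(a_i+b_i)).\tag{16}$$
Hence $|c_i|\lesssim a_i+b_i$, which completes (a). Part (b) follows from (12), (15) and the bounds on $\Omega_i$.

**Step 4: the gradient.** By (a),
$$\partial_{i\alpha}F=\sum_{j,\alpha'}c_{j\alpha'}\int U_j^pY_{j\alpha'}\,\partial_{i\alpha}u .$$
Differentiating the orthogonality conditions in (12) gives
$$\int U_j^pY_{j\alpha'}\,\partial_{i\alpha}u=\int U_j^pY_{j\alpha'}Y_{i\alpha}U_i-\int\partial_{i\alpha}(U_j^pY_{j\alpha'})\,(u-W).$$
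For $j\ne i$ this is $O(q_{ij})$. For $j=i$ it is $\gamma_0\mathbf 1_{\alpha=\alpha'}+O(\delta)$, because $|u-W|\le\delta W$ and $\int U_i^pW\lesssim1$. This proves (c). Since $|c_j|\lesssim\delta$, part (d) follows from (c) and (16).

**Step 5: the energy.** By (12), $\int U_i^pY_{i\alpha}u=\int U_i^pY_{i\alpha}W=O(b_i)$. Testing the equation in (a) with $u$ therefore gives $I(u)=\frac1N\int Ku^{p+1}+O(\delta B)$. Next,
$$\int Ku^{p+1}=\sum_i\int(Kf_i^p+e_i)\big(f_i+(1+O(\delta))v_i\big)\,d\nu_i .$$
In the rest of this step we omit errors $O(\delta(r_i^m+b_i))$. By (9), (11) and (15), the $i$-th term equals
$$NS+(p+1)\Big(-\Gamma(z_i)+\int\psi_i\,d\nu_i+b_i\Big).$$
Integrating the first equation of (12) gives
$$(p-1)\int\psi_i\,d\nu_i=(p+1)\Gamma(z_i)-pb_i .$$
Since $\frac{p+1}{p-1}=\frac N2$, the $i$-th term equals $N\big(S+\Gamma(z_i)-\frac12b_i\big)$. Summing over $i$ proves (e). ∎

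By (e), for large $k$ we have on $\mathcal O$
$$F\le2A,\qquad\text{and}\qquad F\ge0\ \Longrightarrow\ B<2A.\tag{17}$$

## 4. The a priori bound

Dilating all bubbles at the same rate does not change the interactions inside a tower. We therefore dilate the smaller bubbles faster. Let $\kappa=L^{-2}$. For $\rho\ge\max_i\varepsilon_i$ put
$$w(\varepsilon)=\frac{(\rho/\varepsilon)^\kappa-1}{\kappa},\qquad w_i=w(\varepsilon_i)\ge0.$$

**Lemma 3.** *For $\mathbf z\in\mathcal O$ and $i\ne j$,*
$$(w_i\partial_{i0}+w_j\partial_{j0})\,q_{ij}=\Big(\frac s2+o(1)\Big)q_{ij}E_{ij},$$
*where $o(1)\to0$ uniformly as $k\to\infty$, and*
$$E_{ij}\ge\frac\kappa4(w_i+w_j),\qquad\qquad E_{ij}\ge\log t_{ij}-1\quad\text{if }D_{ij}\le\rho.$$

*Proof.* Assume $\varepsilon_j\le\varepsilon_i$, so that $w_j\ge w_i$. Write $t=t_{ij}$ and $\lambda=\varepsilon_i^2/D_{ij}^2\in(0,1)$. Then $\varepsilon_i/\varepsilon_j=\lambda t$, and $t\gtrsim k^{2/s}$ by (4). Define
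$$E_{ij}=w_j-w_i+2(1-\lambda)w_i .$$
If $\lambda\le\frac12$, then $E_{ij}\ge w_j$. If $\lambda>\frac12$, then $\varepsilon_i/\varepsilon_j\ge e$, and
$$E_{ij}\ge w_j-w_i=(w_j+\kappa^{-1})\big(1-(\varepsilon_j/\varepsilon_i)^\kappa\big)\ge\kappa w_j/2 .$$
This proves the first inequality.

Direct differentiation gives
$$(w_i\partial_{i0}+w_j\partial_{j0})q_{ij}=-tQ'(t)\big(E_{ij}-2w_j\varepsilon_j^2/D_{ij}^2\big).$$
Since $\varepsilon_j^2/D_{ij}^2\le1/t=o(\kappa)$, the stated formula follows from (4).

Finally, $w_j-w_i\ge\log(\lambda t)$. If $D_{ij}\le\rho$, then also $2w_i\ge2\log(\rho/\varepsilon_i)\ge\log(1/\lambda)$. Hence $E_{ij}\ge\log t-\lambda\log(1/\lambda)\ge\log t-1$. ∎

Call $\mathbf z\in\mathcal O$ *$\mu$-balanced* if, for all $i$,
$$\partial_{i0}(F+\mu A)\ge0,\qquad\partial_{i\alpha}(F+\mu A)=0\quad(\alpha\ge1).$$

**Proposition 4.** *For large $k$ there is no $\mu$-balanced configuration with*
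$$0\le\mu\le\Lambda^{-1},\qquad0\le F\le\eta\Lambda^{-2},\qquad A+\Lambda F=\eta .$$

*Proof.* Suppose that such configurations exist for a sequence $k\to\infty$. Then $A=(1+o(1))\eta$, and $B=(1+o(1))\eta$ by Proposition 2(e). By (5) we can fix $\beta_1$ with
$$\frac1m<\beta_1<\min\Big\{\frac\beta m,\ \frac\chi s\Big\}.$$
Take $\rho=k^{-\beta_1}$. Then $\varepsilon_i\lesssim\eta^{1/m}=o(\rho)$, so the weights are nonnegative. Proposition 2(d) gives
$$\sum_iw_i\big(\partial_{i0}B-C\delta b_i\big)\le\sum_iw_i\big((1+\mu)\partial_0\Gamma(z_i)+C\delta a_i\big).\tag{18}$$

*The left side.* Since $\delta=o(\kappa)$, Lemma 3 shows that it equals $(\frac s2+o(1))\sum_{i<j}q_{ij}E_{ij}$, a sum of nonnegative terms. By (4) and (6),
$$\sum_{D_{ij}>\rho}q_{ij}\lesssim\rho^{-s}\Big(\sum_i\varepsilon_i^{s/2}\Big)^2=o(\eta).$$
So the pairs with $D_{ij}\le\rho$ carry total interaction $(1+o(1))\eta$. For each of them $q_{ij}\le2\eta$, and hence
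$$\tfrac s2E_{ij}\ge\log(1/\eta)-C=(\beta+o(1))L.$$
The left side of (18) is therefore at least $(\beta+o(1))\eta L$.

*The right side.* Put $\varepsilon_*=(\eta/k)^{1/m}/L$. Since $\kappa L\to0$,
$$w(\varepsilon_*)=\Big(\frac{\beta+1}m-\beta_1+o(1)\Big)L .$$
By Lemma 1 and $a_i\lesssim\Gamma(z_i)$, the indices with $\varepsilon_i\ge\varepsilon_*$ contribute at most
$$(m+o(1))\,w(\varepsilon_*)A=(\beta+1-m\beta_1+o(1))\,\eta L .$$
The function $\varepsilon w(\varepsilon)$ has derivative $(1-\kappa)w-1$, so it increases on $(0,\varepsilon_*]$. By Lemma 1(2) and Hölder's inequality, the other indices contribute at most
$$C\varepsilon_*w(\varepsilon_*)\sum_ir_i^{m-1}\lesssim\varepsilon_*L\,k^{1/m}\eta^{1-1/m}=\eta .$$

Dividing (18) by $\eta L$ and letting $k\to\infty$ gives $\beta\le\beta+1-m\beta_1$. This contradicts $m\beta_1>1$. ∎

## 5. Linking

From now on $k$ is large and fixed. We temporarily impose the constraint $\varepsilon_i\ge\tau$. For $\eta_*,\tau>0$ let
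$$\mathcal K_\tau=\big\{\mathbf z\in\mathcal O:\ \varepsilon_i\ge\tau\ \text{for all }i,\quad\eta_*\le F\le\eta\Lambda^{-2},\quad A+\Lambda F\le\eta\big\}.$$
By (17), $\sum r_i^m+B\lesssim\eta=o(k^{-1-\gamma})$ on $\mathcal K_\tau$. So $\mathcal K_\tau$ is a compact subset of $\mathcal O$.

**Proposition 5.** *There is $\eta_*=\eta_*(k)>0$ such that, for all small $\tau$, the set $\mathcal K_\tau$ contains a $0$-balanced configuration with $\partial_{i0}F=0$ whenever $\varepsilon_i>\tau$.*

*Proof.* **Step 1: a nontrivial family of loops.** Let $\mathrm p:\widetilde M\to M$ be the universal cover and $d_M$ the intrinsic distance. Fix $X_0\in\widetilde M$ and a number $\vartheta>0$ smaller than the injectivity radius. The open set
$$\mathcal D=\{(X,X')\in\widetilde M^2:\ d_M(\mathrm pX,\mathrm pX')<\vartheta\}$$
deformation retracts onto $\{\mathrm pX=\mathrm pX'\}$.

We claim that there are $\ell\ge1$, a smooth map $f:[0,1]^\ell\to\widetilde M$ with $\mathrm pf=\mathrm pX_0$ on the boundary, a field $\mathbb F$, and a class $\omega\in H^\ell(\widetilde M^2,\mathcal D;\mathbb F)$ such that
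$$(X_0,f)^*\omega\ne0\quad\text{in }H^\ell\big([0,1]^\ell,\partial[0,1]^\ell;\mathbb F\big).\tag{19}$$

If $\pi_1(M)\ne0$, take $\ell=1$ and a path $f$ from $X_0$ to another point of its fibre. The endpoints of $(X_0,f)$ lie in different components of $\mathcal D$. Let $\omega$ be the coboundary of the indicator function of one of them.

If $\pi_1(M)=0$, let $\ell\ge2$ be the least positive degree with $H_\ell(M;\mathbb Z)\ne0$. It exists because $M$ is closed and has positive dimension. By the Hurewicz and universal coefficient theorems, there are a based map $f:\mathbb S^\ell\to M$, a finite prime field $\mathbb F$, and $\omega_0\in H^\ell(M;\mathbb F)$ with $f^*\omega_0\ne0$. The class $1\times\omega_0-\omega_0\times1$ vanishes on the diagonal. It therefore lifts to a relative class $\omega$, and this class satisfies (19).

**Step 2: chains of bubbles.** Let $\Sigma=\{0\le t_3\le\dots\le t_k\le1\}$. For $\theta=(\theta',\theta_\ell)\in[0,1]^\ell$, $t\in\Sigma$ and $\varepsilon>0$, let $\mathbf z^0(\theta,t,\varepsilon)$ have all scales equal to $\varepsilon$ and centres
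$$x_1=\mathrm pX_0,\qquad x_2=\mathrm pf(\theta),\qquad x_j=\mathrm pf\big(\theta',\,\theta_\ell+t_j(1-\theta_\ell)\big)\quad(j\ge3).$$
The points $x_2,\dots,x_k$ lie in order on a curve of bounded length. So at least half of the consecutive distances are $O(1/k)$. For $\varepsilon=\varepsilon_+:=C_1k^{-s/(s-m)}$ and large $k$, (4) gives
$$B\gtrsim k(k\varepsilon_+)^s=C_1^{s-m}\,k\varepsilon_+^m .$$
Fix $C_1$, independently of $k$, so large that $B\ge2A$ when $\varepsilon=\varepsilon_+$. For all $\varepsilon\le\varepsilon_+$ we have $A\lesssim k\varepsilon_+^m\lesssim k^{-\beta}$. By (17), for these $\varepsilon$,
$$\mathbf z^0\in\mathcal O\quad\Longrightarrow\quad F<\eta\Lambda^{-2}\ \text{ and }\ A+\Lambda F<\eta.\tag{20}$$

**Step 3: a barrier.** Write $\xi_i=\pi(x_i)$. For small $\lambda>0$, let $\mathcal B$ be the set of configurations with
$$\sum_ir_i^m=\lambda,\qquad d_M(\xi_1,\xi_2)\ge\vartheta,\qquad d_M(\xi_2,\xi_j)=\frac{j\vartheta}{2k}\quad(3\le j\le k).$$
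On $\mathcal B$ the $\xi_i$ have mutual distances at least $\vartheta/(2k)$. Hence $A\asymp\lambda$ and $B\le C(k)\lambda^{s/m}$ there. Since $s>m$, we can fix $\lambda<k\varepsilon_+^m$ and $\eta_*>0$ such that
$$\mathcal B\subset\mathcal O,\qquad F\ge2\eta_*\ \text{ on }\mathcal B.\tag{21}$$

Next fix $\varepsilon_->0$ so small that $k\varepsilon_-^m<\lambda$ and that $2A(\mathbf z^0)<\eta_*$ when $\varepsilon=\varepsilon_-$. Put
$$P=[0,1]^\ell\times\Sigma\times[\varepsilon_-,\varepsilon_+],\qquad P_0=\{\mathbf z^0\in\mathcal O,\ F(\mathbf z^0)\ge\eta_*\}\subset P.$$
For $\tau<\varepsilon_-$, (20) shows that $P_0$ is the preimage of $\mathcal K_\tau$. Thus $P_0$ is closed, and $F(\mathbf z^0)=\eta_*$ on its relative boundary in $P$.

Moreover $P_0\cap\partial P=\emptyset$. On the faces $\varepsilon=\varepsilon_\pm$ this follows from (17). On the other faces two bubbles coincide, so $\mathbf z^0\notin\mathcal O$.

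**Step 4: the chains link the barrier.** Given a configuration and lifts $X_1,X_2$ of $\xi_1,\xi_2$, define
$$\Psi=\Big((X_1,X_2);\ d_M(\xi_2,\xi_3),\dots,d_M(\xi_2,\xi_k),\ \sum_ir_i^m\Big)\in\widetilde M^2\times\mathbb R^{k-1}.$$
Put $y_*=\big(\frac{3\vartheta}{2k},\dots,\frac{k\vartheta}{2k},\lambda\big)$ and
$$\mathcal E=(\mathcal D\times\mathbb R^{k-1})\cup\big(\widetilde M^2\times(\mathbb R^{k-1}\setminus\{y_*\})\big).$$
Then $\Psi\notin\mathcal E$ exactly when the configuration belongs to $\mathcal B$. Let $\Psi^0$ be the map on $P$ defined by $\mathbf z^0$ and the lifts $(X_0,f(\theta))$.

Deform each coordinate $d_M(\xi_2,\xi_j)$ of $\Psi^0$ linearly to $\vartheta t_j$. Throughout this homotopy $\partial P$ is mapped into $\mathcal E$:

- If $\theta\in\partial[0,1]^\ell$, then $(X_1,X_2)\in\mathcal D$.
- If $t_3=0$, a distance coordinate vanishes. If $t_j=t_{j+1}$, two distance coordinates agree.
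- If $t_k=1$, then $\xi_k=\xi_1$. So either $(X_1,X_2)\in\mathcal D$, or the last distance coordinate is at least $\vartheta$.
- If $\varepsilon=\varepsilon_\pm$, the final coordinate differs from $\lambda$.

The homotopy ends at the product of $(X_0,f)$ with $(t,\varepsilon)\mapsto(\vartheta t,k\varepsilon^m)$. The second factor has degree $\pm1$ at $y_*$. Let $\iota$ generate $H^{k-1}(\mathbb R^{k-1},\mathbb R^{k-1}\setminus\{y_*\};\mathbb F)$. By (19) and the Künneth formula,
$$(\Psi^0)^*(\omega\times\iota)\ne0\quad\text{in }H^{\ell+k-1}(P,\partial P;\mathbb F).\tag{22}$$

**Step 5: deformation.** Suppose that the proposition fails for some $\tau<\varepsilon_-$. At a point of $\mathcal K_\tau$ consider the following covectors: $dF$; the covector $d(A+\Lambda F)$ if $A+\Lambda F=\eta$; and $-d\varepsilon_i$ for each $i$ with $\varepsilon_i=\tau$.

No convex combination of them vanishes. Indeed, the $d\varepsilon_i$ are independent, so a vanishing combination can be normalized to
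$$d(F+\mu A)=\sum_{\varepsilon_i=\tau}\mu_i\,d\varepsilon_i,\qquad\mu_i\ge0,\quad0\le\mu\le\Lambda^{-1},$$
where $\mu=0$ unless $A+\Lambda F=\eta$. The case $\mu=0$ is excluded by our supposition. The case $\mu>0$ is excluded by Proposition 4.

By separation of convex sets and a partition of unity, there is a smooth vector field near $\mathcal K_\tau$ on which all these covectors are strictly negative at each point of $\mathcal K_\tau$. Its trajectories can leave $\mathcal K_\tau$ only through $\{F=\eta_*\}$. They reach this level transversally and in bounded time. So the flow defines a strong deformation retraction of $\mathcal K_\tau$ onto $\mathcal K_\tau\cap\{F=\eta_*\}$.

Apply this retraction to $\mathbf z^0$ on $P_0$, and leave $\mathbf z^0$ unchanged elsewhere. By Step 3 this is a continuous homotopy, stationary on $\partial P$. At its end every configuration either lies outside $\mathcal O$ or has $F\le\eta_*$. By (21), none lies in $\mathcal B$.

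Lifting the motion of $\xi_1$ and $\xi_2$ to $\widetilde M$, we obtain a homotopy relative to $\partial P$ from $\Psi^0$ to a map into $\mathcal E$. This contradicts (22). ∎

## 6. Proof of Theorem A(a)

Let $\mathbf z^\tau$ be given by Proposition 5. Keeping $k$ fixed, let $\tau\to0$ along a sequence for which $(x_i,\varepsilon_i)\to(\bar x_i,\bar\varepsilon_i)$ for every $i$. In this section $o(\cdot)$ refers to that limit. Let $\mathcal S=\{i:\bar\varepsilon_i>0\}$ be the set of surviving bubbles.

**Lemma 6.** *If $k$ is large and $i\notin\mathcal S$, then $\bar x_i\in M$.*

*Proof.* Suppose that $\bar x=\bar x_i\notin M$. Put $\bar d=d(\bar x)$ and $J=\{j\notin\mathcal S:\bar x_j=\bar x\}$. If $j\in J$ and $j'\notin J$, then $D_{jj'}$ stays bounded below. Since $s>2$, it follows that $q_{jj'}=o(\varepsilon_j)$. Also $a_j=\varepsilon_j(\bar d^{\,m-1}+o(1))$ for $j\in J$.

Use the weights of §4 with $\rho=1$, and set
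$$X=\sum_{j\in J}w_j\varepsilon_j>0,\qquad Z=\sum_{j\in J}w_jb_j .$$
Lemma 3 gives the first inequality below. The second follows from $\partial_{j0}F\ge0$, Proposition 2(d) and Lemma 1(3):
$$c\kappa Z-o(X)\le\sum_{j\in J}w_j\partial_{j0}B\le C\delta\big(\bar d^{\,m-1}X+Z\big)+o(X).$$
For large $k$ we conclude that $Z\le C(\delta/\kappa)\,\bar d^{\,m-1}X+o(X)$.

Similarly, the equations $\partial_{j\alpha}F=0$ for $\alpha\ge1$ give
$$c_1|\nabla K(\bar x)|\,X\le CZ+C\delta\,\bar d^{\,m-1}X+o(X).$$
Hence $|\nabla K(\bar x)|\le C(\delta/\kappa)\,\bar d^{\,m-1}$, with $C$ independent of $k$. For large $k$ this contradicts (K2). ∎

Let $\bar A$, $\bar B$ and $\bar W$ denote $A$, $B$ and $W$ for the family $(\bar x_i,\bar\varepsilon_i)_{i\in\mathcal S}$. By Lemma 6, $\Gamma(z_i^\tau)\to0$ for $i\notin\mathcal S$. So $\bar A=\lim A(\mathbf z^\tau)$, and (17) gives
$$\eta_*/2\le\bar A\le\eta,\qquad\bar B\le2\bar A.\tag{23}$$
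In particular $\mathcal S$ is not empty.

For $i\in\mathcal S$ and small $\tau$, all the derivatives $\partial_{i\alpha}F$ vanish. Moreover $q_{ij}\to0$ for $j\notin\mathcal S$. Proposition 2(c) and $b_i\le\delta$ give
$$\max_{i\in\mathcal S}|c_i|\le C\delta\max_{i\in\mathcal S}|c_i|+o(1).$$
So $c_i\to0$ for $i\in\mathcal S$. For $i\notin\mathcal S$ the $c_i$ are bounded and $U_i^p\to0$ in $L^1(\mathbb R^N)$. Thus the multiplier term in Proposition 2(a) tends to zero in $L^1$.

The functions $u(\mathbf z^\tau)\le2W$ are bounded in $L^{p+1}$, and by their equation they are bounded in $D^{1,2}$. A subsequence converges weakly in $D^{1,2}$ and strongly in $L^p_{\rm loc}$ to a function $u_k$ satisfying
$$-\Delta u_k=Ku_k^p,\qquad(1-\delta)\bar W\le u_k\le(1+\delta)\bar W.\tag{24}$$
So $u_k$ is a positive solution of (1), with $n_k=|\mathcal S|$ bubbles. By (23), $\bar\varepsilon_i+d(\bar x_i)\lesssim\eta^{1/m}$, which tends to zero as $k\to\infty$. This proves Theorem A(a). ∎

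## 7. Proof of Theorem A(b) and Corollary B

We drop the bars. All sums now run over $\mathcal S$, and $o(\cdot)$ refers to $k\to\infty$. Taking weak limits in Proposition 2(b) as $\tau\to0$, we have
$$\varphi:=-\Delta u_k=\sum_iU_i^p(1+g_i),\qquad\|g_i\|_\varrho\lesssim1,\quad\|g_i\|_1\lesssim r_i^m+b_i .$$
Put $\varphi_i=U_i^p(1+|g_i|)$. By (3),
$$G*\varphi_i\lesssim U_i,\qquad\int\varphi_i\lesssim\varepsilon_i^{s/2}.\tag{25}$$
The second bound follows from the first by letting $|y|\to\infty$ and using Fatou's lemma.

Suppose that, along a subsequence, the sets of centres converge in the Hausdorff sense to a finite set $\Xi\subset M$. We derive a contradiction from a Pohozaev identity.

**The vector field.** Let $\mathsf P_\xi$ be the orthogonal projection onto $T_\xi M$. Near each $\xi_0\in\Xi$ define
$$V(x)=x-\pi(x)+\mathsf P_{\pi(x)}\big(\pi(x)-\xi_0\big).$$
Then $DV(\xi_0)=\mathrm{Id}$. By (K3), $V\cdot\nabla K\le-c\,d^m$ near $\xi_0$. Using nonnegative cutoffs, we obtain a fixed smooth compactly supported field $V$ that has these properties near $\Xi$ and satisfies $V\cdot\nabla K\le0$ everywhere. By (24), for large $k$,
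$$-\int(V\cdot\nabla K)\,u_k^{p+1}\ge c\sum_i\int_{|y-x_i|<\varepsilon_i}d^m\,U_i^{p+1}\ge c'\sum_ir_i^m\ge c''A.\tag{26}$$

**The identity.** Compute $\int\varphi\,V\cdot\nabla u_k$ in two ways. First use $\varphi=Ku_k^p$ and integrate by parts. Then use $u_k=G*\varphi$ and symmetrize. The result is
$$\int(V\cdot\nabla K)\,u_k^{p+1}=\iint H(x,y)\,G(x-y)\,\varphi(x)\varphi(y)\,dx\,dy,$$
where
$$H(x,y)=N\,\frac{(V(x)-V(y))\cdot(x-y)}{|x-y|^2}-\operatorname{div}V(x).$$
The function $H$ is bounded. It tends to zero as $(x,y)\to(\xi_0,\xi_0)$, for each $\xi_0\in\Xi$.

The same identity holds for $U_i$ with $K\equiv1$, and then its left side vanishes. Subtracting these identities gives
$$\int(V\cdot\nabla K)\,u_k^{p+1}=\iint H\,\Theta,\qquad\Theta=G(x-y)\Big[\varphi(x)\varphi(y)-\sum_iU_i^p(x)U_i^p(y)\Big].\tag{27}$$

**The estimate.** Expand $\Theta$ as a sum over pairs $(i,j)$. By (25), the $(i,i)$ term has $L^1$ norm $O(\|g_i\|_1)$. For $i\ne j$, the $(i,j)$ term has $L^1$ norm at most
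$$\int\varphi_i\,(G*\varphi_j)\lesssim\int\varphi_iU_j=\int(G*\varphi_i)\,U_j^p\lesssim q_{ij}.$$
Hence $\iint|\Theta|\lesssim A+B\lesssim A$, by (23).

Fix $\lambda>0$. On the set where $\operatorname{dist}(x,\Xi)<\lambda$ and $|x-y|<\lambda$, we have $|H|\le C_V\lambda$. On the complement, (25) and (6) give
$$\iint|\Theta|\le C_\lambda\Big(\sum_i\varepsilon_i^{s/2}\Big)^2=o(A).$$
Here we used $W(x)\le C_\lambda\sum_i\varepsilon_i^{s/2}$ when $\operatorname{dist}(x,\Xi)\ge\lambda$, and $G(x-y)\le C_\lambda$ when $|x-y|\ge\lambda$.

Since $\lambda$ is arbitrary, the right side of (27) is $o(A)$. This contradicts (26).

**Conclusion.** Every subsequential Hausdorff limit of the sets of centres is therefore infinite. Its points are blow-up points, because $u_k(x_i)\gtrsim\varepsilon_i^{-s/2}\to\infty$. It also follows that $n_k\to\infty$. By (24), $\int u_k^{p+1}\gtrsim n_k\to\infty$, and the Sobolev inequality gives $\int|\nabla u_k|^2\to\infty$. This proves Theorem A(b). ∎

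*Proof of Corollary B.* Take a component of the manifold of maxima, and project stereographically from a point outside it. The function $\frac{N-2}{4(N-1)}K$ satisfies (K1)–(K3) with $m=2<N-2$. By (24), each $u_k/U$ is bounded above and below by positive constants. So $u_k$ corresponds to a bounded positive weak solution on $\mathbb S^N$, which is smooth by elliptic regularity. The metric $u_k^{4/s}|dy|^2$ has scalar curvature $K$, and its volume $\int u_k^{p+1}$ tends to infinity. ∎

## References

[Ba] A. Bahri, *Critical Points at Infinity in Some Variational Problems*, Pitman Research Notes in Mathematics 182, Longman, 1989.

[DMW] L. Duan, M. Musso, S. Wei, *Doubling the equatorial for the prescribed scalar curvature problem on $\mathbb S^N$*, arXiv:2205.14482.

[GMPY] Y. Guo, M. Musso, S. Peng, S. Yan, *Non-degeneracy of multi-bump solutions for the prescribed scalar curvature equations and applications*, arXiv:2106.15423.

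[JP] W. Ji, Y. Pu, *Finitely many solutions for the prescribed scalar curvature problem at the critical flatness order*, arXiv:2610.32707.

[Le] M. C. Leung, *Construction of blow-up sequences for the prescribed scalar curvature equation on $S^n$. IV. Clustered blow-ups*, arXiv:2107.07749.

[LF] L. A. Lyusternik, A. I. Fet, *Variational problems on closed manifolds*, Dokl. Akad. Nauk SSSR 81 (1951).

[PWW] S. Peng, C. Wang, S. Wei, *Constructing solutions for the prescribed scalar curvature problem via local Pohozaev identities*, J. Differential Equations 267 (2019).

[Re] O. Rey, *The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent*, J. Funct. Anal. 89 (1990).

[St] M. Struwe, *The existence of surfaces of constant mean curvature with free boundaries*, Acta Math. 160 (1988).

[WY] J. Wei, S. Yan, *Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$*, J. Funct. Anal. 258 (2010); arXiv:0804.4030.
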